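\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,fullpage,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf E}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cost}{\mathrm{cost}}

\begin{document}
\title{Testing Subadditive Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{subadditive valuation} on $n$ items is a monotone function $f:2^{[n]}\to\R_{\ge0}$ with $f(A\cup B)\le f(A)+f(B)$ for all $A,B$. These functions model buyers who see no complementarities among the items, and they contain the other standard complement-free classes.

We show that $\poly(n/\eps)$ value queries distinguish subadditive valuations from functions that differ from every such valuation on an $\eps$-fraction of the sets. The tester is non-adaptive, has one-sided error and runs in polynomial time. The best earlier bound we know of, due to Bhaskar and Kumar, is $2^{n/2+o(n)}$ for fixed $\eps$. Since $\Omega(n)$ queries are necessary, the query complexity is $n^{\Theta(1)}$ for every small fixed $\eps$. The main step is a removal lemma with polynomial bounds, proved by maximizing entropy over fractional packings of violated constraints.
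\end{abstract}

\section{Introduction}

A set function $f:2^{[n]}\to\R_{\ge0}$ is \emph{monotone} if $f(A)\le f(B)$ whenever $A\subseteq B$. It is a \emph{subadditive valuation} if, in addition, $f(A\cup B)\le f(A)+f(B)$ for all $A,B$. Additive, gross substitutes, monotone submodular and fractionally subadditive (XOS) valuations all belong to this class \cite{LLN}. Subadditivity alone is enough for strong guarantees in combinatorial auctions, such as Feige's $2$-approximation of the optimal welfare with demand queries \cite{Fei}.

A valuation has $2^n$ values, so it is normally presented through an oracle. Before relying on a guarantee of this kind, one would like to check its hypothesis.
\begin{quote}\emph{Do polynomially many value queries suffice to tell a subadditive valuation from a function that is far from all of them?}\end{quote}
Here $f$ is \emph{$\eps$-far} if it disagrees with every subadditive valuation on at least $\eps2^n$ sets. A one-sided tester must always accept a subadditive valuation, and must reject an $\eps$-far function with probability at least $2/3$.

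Our main result (Corollary~\ref{cor:main}) is that the answer is yes: $\poly(n/\eps)$ non-adaptive queries suffice, with no assumption on the values of $f$. We make no attempt to optimize the polynomial. The usual normalization $f(\emptyset)=0$ can be added to the definition at the price of one query, because lowering the value at $\emptyset$ to zero preserves membership in the class.

To see the difficulty, call $(T;A_1,\dots,A_r)$, with $r\ge1$, a \emph{violated cover} if $T\subseteq\bigcup_jA_j$ and $f(T)>\sum_jf(A_j)$. A far function has $\Omega(\eps2^n/n)$ disjoint violated covers. This does not tell a tester where to look. There are $7^n$ covers with $r=2$ alone, the sets in a violated cover may be correlated in an arbitrary way, and $r$ may be large. The inequality may also fail by so little that rounding the values destroys it. Theorem~\ref{thm:bundle} shows that, for monotone $f$, violations nevertheless appear with inverse polynomial probability in one fixed random experiment.

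That experiment queries sets of very different sizes, so closeness to a monotone function under the uniform distribution is too weak for our purposes. Our second result (Theorem~\ref{thm:edge}) is that monotonicity can be tested with polynomially many queries even when all layers of the hypercube carry the same weight.

\paragraph{Related Work}
The closest work is that of Bhaskar and Kumar \cite{BK}, who study when a partial function extends to a valuation of a given class. They use covers to characterize extendability, as we do, and obtain testers for subadditive and XOS valuations with $2^{n/2+O(\sqrt{n\log(1/\eps)})}$ queries. Seshadhri and Vondr\'ak \cite{SV} had earlier given a subexponential tester for submodularity. Blais and Bommireddi \cite{BB} test several classes of bounded valuations in $\ell_p$ distance, where small perturbations of the values can be ignored. That is not possible in our setting.

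For the uniform distribution, real-valued monotonicity is testable with polynomially many queries by Dodis et al.\ \cite{DGLRRS}, and needs $\Omega(n)$ queries by Blais, Brody and Matulef \cite{BBM}. Our handling of values one binary digit at a time is in the spirit of the range reduction in \cite{DGLRRS}. Theorem~\ref{thm:bundle} is related to the removal lemma of Friedgut and Regev for Kneser graphs \cite{FR}, which concerns pairs of sets and has tower-type bounds.

\subsection{Random Chains: Convexity of Entropy}

Both results rest on one tool. \emph{Layer} $t$ consists of the sets of size $t$. A \emph{chain} from layer $a$ to layer $m$ is a sequence $Z_a\subset Z_{a+1}\subset\dots\subset Z_m$ with $|Z_t|=t$, and $J_t$ denotes the element of $Z_{t+1}\setminus Z_t$. Entropy $H$ and relative entropy $\KL$ use natural logarithms. For a random chain with a finite-valued label $\Theta$, put
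\begin{gather*}
\alpha_t=\ln(n-t)-H(J_t\mid Z_t,\Theta),\qquad
\beta_t=\ln(t+1)-H(J_t\mid Z_{t+1},\Theta),\\
\Delta_t=\ln\tbinom nt-H(Z_t,\Theta).
\end{gather*}
The nonnegative numbers $\alpha_t$ and $\beta_t$ measure how far a step up and a step down are from uniform. Expanding $H(Z_t,Z_{t+1},\Theta)$ in two ways gives $\Delta_{t+1}-\Delta_t=\alpha_t-\beta_t$.

\begin{theorem}\label{thm:chain}
Let $a<m$. Every labeled random chain from layer $a$ to layer $m$ can be replaced by one with the same laws of $(Z_a,\Theta)$ and of $(Z_m,\Theta)$, for which $\Delta_t$ is convex in $t$ and
\begin{equation}\label{eq:chain}
\beta_a-\alpha_a\ \ge\ \frac{\Delta_a-\Delta_m}{m-a}+\frac{m-a-1}{2n}\,\alpha_a .
\end{equation}
\end{theorem}
\begin{proof}
Among all laws with the two prescribed marginals, take the one of maximum entropy. It is unique by strict concavity. Two operations preserve the constraints and do not lower the entropy: exchanging $J_t$ with $J_{t+1}$, and passing to the Markov chain that, given $\Theta$, has the same laws of consecutive pairs. Hence our law is invariant under these exchanges and is Markov given $\Theta$.

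Let $h_t=H(J_t\mid Z_t,\Theta)$. The two properties give
\[
h_{t+1}=H(J_{t+1}\mid Z_t,J_t,\Theta)=h_t-I(J_t;J_{t+1}\mid Z_t,\Theta).
\]
Fix $(Z_t,\Theta)$, and let $p$ be the common conditional law of $J_t$ and $J_{t+1}$. These two elements are distinct, an event of probability $1-\sum_jp_j^2\le1-e^{-H(p)}$ under $p\times p$. So their mutual information is at least $-\ln(1-e^{-H(p)})$. This expression is convex in $H(p)$, and Jensen's inequality yields $e^{h_{t+1}}\le e^{h_t}-1$.

Equivalently, $(n-t)(1-e^{-\alpha_t})$ is nondecreasing. Since $1-e^{-sx}\le s(1-e^{-x})$ for $s\ge1$ and $x\ge0$, the sequence $(n-t)\alpha_t$ is nondecreasing too. The same argument for the reversed chain of complements shows that $(t+1)\beta_t$ is nonincreasing. In particular $\alpha_t-\beta_t$ is nondecreasing, which is the convexity. Moreover $\alpha_t\ge(1+\frac{t-a}n)\alpha_a$ and $\beta_t\le\beta_a$. Summing $\alpha_t-\beta_t$ over $a\le t<m$ proves \eqref{eq:chain}.
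\end{proof}

Give each set the weight $w(S)=1/\binom n{|S|}$, so that every layer has total weight one. For a nonnegative measure on chains, the \emph{load} of a set is the mass of the chains through it.

\begin{corollary}\label{cor:route}
Suppose a measure on chains from layer $a$ to layer $m$ puts load at most $w(S)$ on every set $S$ in these two layers. Then some measure with the same loads on these two layers puts load at most $w(S)$ on every set $S$.
\end{corollary}
\begin{proof}
Among measures with the given end loads, minimize $\sum_S\mathrm{load}(S)^2/w(S)$. Suppose the largest ratio $\mathrm{load}(S)/w(S)$ is $\lambda>1$. Let $t$ be the lowest layer where it is attained, so $a<t<m$, and let $V$ be the family of sets attaining it there. The chains through $V$ have mass $\lambda w(V)$. For a random one of them, with a constant label,
\[
\Delta_{t-1}<\ln\frac1{w(V)},\qquad \Delta_{t+1}\le\ln\frac1{w(V)}.
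\]
By Theorem~\ref{thm:chain}, the laws of $Z_{t-1}$ and $Z_{t+1}$ can be joined by a random two-step chain with $\Delta_t<\ln(1/w(V))$. Its middle set must lie outside $V$ with positive probability. Reroute a small fraction of the chains through $V$ in this way, reattaching their lower and upper portions. Only the loads in layer $t$ change, and some load moves from ratio $\lambda$ to smaller ratios. The objective decreases to first order, a contradiction.
\end{proof}

\paragraph{Comparison with Routing and Transport}
Lehman and Ron \cite{LR} join matched sets in two layers by vertex-disjoint chains. Corollary~\ref{cor:route} is a fractional counterpart with normalized capacities. Theorem~\ref{thm:chain} is a discrete-time relative of the convexity of entropy along Schr\"odinger bridges on the hypercube, due to Samson \cite{Sam}. An inequality of the form $e^{h_{t+1}}\le e^{h_t}-1$ also underlies the entropic Kruskal--Katona theorem of Chao and Yu \cite{CY}.

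\section{Reducing to Monotone Functions}

The first procedure examines one edge of the hypercube, at a uniformly random height.

\begin{center}\fbox{\begin{minipage}{.9\textwidth}
Procedure \textbf{Edge}
\begin{enumerate}
\item Choose, uniformly at each step, $t\in\{0,\dots,n-1\}$, a set $S$ of size $t$, and $j\notin S$.
\item Reject if $f(S)>f(S\cup\{j\})$.
\end{enumerate}
\end{minipage}}\end{center}

The \emph{level} $\ell(\theta)$ of a positive integer $\theta$ is the largest $\ell$ such that $2^\ell$ divides $\theta$. We will twice use the following observation. If $\theta<\theta'$ both have level $\ell$, then $\theta+2^\ell$ is at most $\theta'$ and has a higher level.

\begin{theorem}\label{thm:edge}
If \textbf{Edge} rejects $f:2^{[n]}\to\R_{\ge0}$ with probability $p$, then there is a monotone $g:2^{[n]}\to\R_{\ge0}$ with $w(\{S:f(S)\ne g(S)\})\le12n^6p$.
\end{theorem}
\begin{proof}
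Let $V$ be the family of lower endpoints of edges on which $f$ decreases. Then $w(V)\le n^2p$. Let $\rho(S)<2^n$ be the number of distinct values of $f$ below $f(S)$.

Fix layers $a<m$. Consider triples $(x,y,\theta)$ with $x\subset y$, $|x|=a$, $|y|=m$ and $\theta$ an integer satisfying $\rho(x)\ge\theta>\rho(y)$. A \emph{packing} assigns nonnegative masses to triples so that each set $S$ is an endpoint of mass at most $w(S)$. Its \emph{score} is the sum of mass times $n+\ell(\theta)$, a factor that lies in $[n,2n]$. Say that $\theta$ \emph{passes through} $z$ if some triple $(x,y,\theta)$ of positive mass has $x\subseteq z\subseteq y$.

We claim that in a packing of maximum score, at most $3n^2$ thresholds pass through any $z$. Suppose $\theta_1<\dots<\theta_L$ have the same level $\ell$ and pass through $z$, by way of triples $(x_s,y_s,\theta_s)$. Remove the same small mass from each of these triples, and add it to each of
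\[
(x_{s+1},\,y_s,\,\theta_s+2^\ell),\qquad 1\le s<L.
\]
These are valid triples, and no capacity is exceeded. The score changes by at least $L-1-2n$ times the chosen mass. Hence $L\le2n+1$, and the claim follows because there are $n$ levels.

Take a packing of maximum score. For each $\theta$ separately, join the pairs by chains and apply Corollary~\ref{cor:route}. The endpoints of the new chains again form a packing of maximum score, so the claim applies to them. The total load on each $z$ is therefore at most $3n^2w(z)$. Every chain meets $V$, so the packing has mass at most $3n^2w(V)$. Comparing scores, every packing has mass at most $6n^2w(V)$.

A packing of maximum mass saturates an endpoint of every pair $x\subset y$ in these layers with $f(x)>f(y)$. The saturated sets have weight at most $12n^2w(V)$. Delete them, for each of the at most $n^2$ pairs of layers. On the remaining sets $f$ is monotone. Let $g(S)$ be the largest value of $f$ on a remaining subset of $S$, or zero if there is none.
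\end{proof}

\section{Finding a Violated Cover}

The second procedure splits the items into three large classes and also draws $k$ small bundles. We write $K=\ln(n/\eps)$ and set $k=\lceil2CK\rceil$, where $C$ is the absolute constant of Lemma~\ref{lem:spread}.

\begin{center}\fbox{\begin{minipage}{.9\textwidth}
Procedure \textbf{Bundle}$(\eps)$
\begin{enumerate}
\item Choose $\chi\in\{0,1,2\}^n$ uniformly, and let $B_i=\{j:\chi_j=i\}$.
\item Choose $R_1,\dots,R_k\subseteq[n]$ by putting each item in each $R_b$ independently with probability $1/(4k)$. For $I\subseteq[k]$, let $W_I=\bigcup_{b\in I}R_b$.
\item For every $I\subseteq[k]$, query $W_I$, $B_1\setminus W_I$, $B_2\setminus W_I$ and $B_1\cup B_2\cup W_I$.
\item Reject if, for some $I$ and some partition $I_1,\dots,I_l$ of $I$ (with $l=0$ if $I=\emptyset$),
\[
\textstyle f(B_1\cup B_2\cup W_I)>f(B_1\setminus W_I)+f(B_2\setminus W_I)+\sum_{j=1}^lf(W_{I_j}).
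\]
\end{enumerate}
\end{minipage}}\end{center}

\begin{theorem}\label{thm:bundle}
Let $n$ exceed an absolute constant and let $e^{-n/400}\le\eps\le1$. If $f:2^{[n]}\to\R_{\ge0}$ is monotone and $\eps$-far, then \textbf{Bundle}$(\eps)$ rejects with probability at least $(\eps/n)^{O(1)}$.
\end{theorem}

\begin{corollary}\label{cor:main}
Subadditive valuations have a non-adaptive one-sided tester that uses $\poly(n/\eps)$ queries and arithmetic operations. For every sufficiently small fixed $\eps$, the query complexity of testing them is $n^{\Theta(1)}$.
\end{corollary}
\begin{proof}
If $n$ is bounded or $\eps<2e^{-n/400}$, read and check the whole function. Otherwise, repeat \textbf{Edge} and \textbf{Bundle}$(\eps/2)$ polynomially many times. Neither rejects a subadditive valuation, and dynamic programming over subsets of $[k]$ performs step 4 with $O(3^k)$ operations.

Let $f$ be $\eps$-far. Let $\delta$ be the bound of Theorem~\ref{thm:bundle} for $\eps/2$, and put $\eta=\min\{\eps/2,\delta/2^{k+3}\}$. If \textbf{Edge} rejects with probability at least $\eta/(12n^6)$, we are done. If not, Theorem~\ref{thm:edge} gives a monotone $g$ with $w(\{f\ne g\})\le\eta$. A random set whose law is invariant under permutations of $[n]$ lands in $\{f\ne g\}$ with probability at most $\eta$. This applies to a uniform set, so $g$ is $(\eps/2)$-far. It also applies to each of the $2^{k+2}$ queries of \textbf{Bundle}, which therefore rejects $f$ with probability at least $\delta/2$.

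For the lower bound, every monotone function with values in $[1,2]$ is a subadditive valuation. An increasing map of the range into $[1,2]$ thus reduces monotonicity testing to our problem, and the $\Omega(n)$ bound of \cite{BBM} applies, even to adaptive two-sided testers.
\end{proof}

The plan for Theorem~\ref{thm:bundle} is as follows. In a violated cover, the sets $[n]\setminus T$, $A_1$, $A_2$ and $A_3\cup\dots\cup A_r$ cover $[n]$, so they can be shrunk to a partition into four parts. We choose a fractional packing of such partitions with as much entropy as possible, charging for the size of the fourth part. One of the first three parts is substantially smaller than the set it came from, and Theorem~\ref{thm:chain} lets it absorb another item. This move cannot improve the packing. We deduce that the first three parts are close to a uniform coloring and that the fourth has $O(K)$ items. The bundles then pay for those items.

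From now on $f$, $n$ and $\eps$ are as in Theorem~\ref{thm:bundle}. Until the final proof, $k$ may be any positive integer, and no implied constant depends on it.

\subsection{Good Sets}

Let $\mu_p$ be the law of a set containing each item independently with probability $p$. A union of $t$ independent samples of $\mu_p$ contains each item with probability at most $tp$. So every family $\mathcal D$ closed under taking subsets satisfies the standard sprinkling inequality
\begin{equation}\label{eq:sprinkle}
\mu_{p'}(\mathcal D)\le\mu_p(\mathcal D)^t\qquad\text{whenever } tp\le p'.
\end{equation}

\begin{definition}
Let $\gamma=\eps/4^{k+1}$. A set $A$ is \emph{good} if $\mu_{1/4}\{S:f(S\cup P)\le f(A)\}\ge\gamma$ for every $P\subseteq A$ with $|P|\le k$.
\end{definition}

The next proof adapts an encoding argument that Lovett, Wu and Zhang use to compress decision lists \cite{LWZ}.

\begin{lemma}\label{lem:good}
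At most an $\eps/4$ fraction of all sets are not good.
\end{lemma}
\begin{proof}
List these sets as $A_1,A_2,\dots$ in nonincreasing order of $f$, and let $P_t\subseteq A_t$ witness the failure of $A_t$. Let $\iota(S)$ be the least $t$ with $P_t\subseteq S$, if there is one, and define
\[
\mathcal D_t=\{S: f(S\cup P_t)\le f(A_t)\text{ and }\iota(S\cup P_t)=t\}.
\]
Each $\mathcal D_t$ is closed under taking subsets, and $\mu_{1/4}(\mathcal D_t)<\gamma$. The set $S\cup P_t$ is distributed as $S$ conditioned on containing $P_t$. Hence $\mu_{1/4}(\mathcal D_t)\le4^k\mu_{1/4}\{\iota=t\}$, and $\sum_t\mu_{1/4}(\mathcal D_t)\le4^k$.

Every $A_s$ lies in $\mathcal D_t$ for $t=\iota(A_s)\le s$. By \eqref{eq:sprinkle}, the fraction of listed sets is at most $\sum_t\mu_{1/4}(\mathcal D_t)^2\le4^k\gamma$.
\end{proof}

\subsection{Packings of Violated Covers}

Call a set \emph{usable} if it is good and its size lies in $[0.45n,0.55n]$. By Lemma~\ref{lem:good} and Hoeffding's inequality, the fraction of unusable sets is at most $\eps/4+2e^{-n/200}\le\eps/2$.

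\begin{claim}\label{cl:match}
There are $m_0,m_1,m_2\ge0.45n$ and at least $\eps2^n/(2(n+1)^4)$ violated covers $(T;A_1,\dots,A_r)$ of usable sets, no two sharing a set, with $r\ge2$ and $(n-|T|,|A_1|,|A_2|)=(m_0,m_1,m_2)$.
\end{claim}
\begin{proof}
Suppose a family $\mathcal F$ contains no violated cover. Let $g(S)$ be the least value of $\sum_jf(A_j)$ over covers of $S$ by one or more members of $\mathcal F$ (infinite if there is none), capped at $\max f$. Then $g$ is a subadditive valuation that agrees with $f$ on $\mathcal F$. So $\mathcal F$ omits at least $\eps2^n$ sets.

Every violated cover contains one with $r\le n$, and $r\ge2$ because $f$ is monotone. A maximal disjoint collection of such covers among the usable sets therefore has at least $\eps2^n/(2(n+1))$ members. Keep those with the most common triple of sizes.
\end{proof}

Define three monotone functions by $g_0(X)=-f([n]\setminus X)$ and $g_1=g_2=f$. List the values of $g_i$, with multiplicity, as $v_i(1)\ge\dots\ge v_i(2^n)$. Let $\cost(D)$ be the least value of $\sum_jf(A_j)$ over covers of $D$ by good sets. Thus $\cost(\emptyset)=0$, and the cost is infinite if no cover exists.

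\begin{definition}
A \emph{state} $\sigma=(c,\theta)$ consists of a coloring $c\in\{0,1,2,*\}^n$, with classes $Y_0,Y_1,Y_2,D$, and thresholds $\theta=(\theta_0,\theta_1,\theta_2)\in[2^n]^3$, such that
\begin{equation}\label{eq:state}
v_0(\theta_0)+v_1(\theta_1)+v_2(\theta_2)+\cost(D)<0.
\end{equation}
A \emph{record} is a state together with \emph{witnesses} $X_0,X_1,X_2$ satisfying $Y_i\subseteq X_i$, $|X_i|=m_i$ and $g_i(X_i)\le v_i(\theta_i)$. A \emph{packing} is now a nonnegative measure on records in which, for every $i$ and $X$, the records with $X_i=X$ have mass at most $2^{-n}$.
\end{definition}

Inequality \eqref{eq:state} survives when a threshold is raised or $D$ is shrunk. Each cover of Claim~\ref{cl:match} gives a record with witnesses $[n]\setminus T,A_1,A_2$. Indeed, choose $\theta_i$ with $v_i(\theta_i)=g_i(X_i)$, and color each item by the first witness that contains it, or by $*$ if there is none. Giving these records mass $2^{-n}$ each yields a packing.

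The \emph{score} of a packing is the sum of mass times $3n+\sum_i\ell(\theta_i)$, a factor that lies in $[3n,6n]$. Write $\pi(\sigma)$ for the mass that a packing $\pi$ gives to the records with state $\sigma$. Among the packings of maximum score, fix one that maximizes
\[
\Psi(\pi)=-\sum_\sigma\pi(\sigma)\bigl(\ln\pi(\sigma)+|D|\ln n\bigr).
\]
Comparing scores with the packing above shows that its total mass $M$ is at least $\eps/(4(n+1)^4)$.

\begin{claim}\label{cl:few}
For each $i$ and $Y$, the records in the support of $\pi$ with $Y_i=Y$ have at most $(n+1)(6n+1)$ distinct values of $\theta_i$.
\end{claim}
\begin{proof}
Suppose $L$ of these records have distinct thresholds $\theta_i$ of the same level $\ell$, and sort them by increasing threshold. Take the same small mass from each. In every one but the last, raise $\theta_i$ by $2^\ell$ and replace $X_i$ by the witness $X_i$ of the next record. Discard the mass taken from the last. The result is a packing, and the score changes by at least $L-1-6n$ times the chosen mass. So $L\le6n+1$, and there are $n+1$ levels.
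\end{proof}

\subsection{The Optimal Packing Is Spread Out}

We first choose the class that will absorb an item. Let $q_i(a)$ be the probability that $|Y_i|=a$ under $\pi/M$, and put $\tau(a)=\frac92(\frac13-\frac an)+\frac1n$.

\begin{claim}\label{cl:size}
There are $i\in\{0,1,2\}$ and $a\le0.4n-1$ with $q_i(a)\ge1/(3n^3)$ and $q_i(a+1)\le e^{\tau(a)}q_i(a)$.
\end{claim}
\begin{proof}
Let $b=\lfloor0.4n\rfloor$. Since $1+\tau\le3$, it suffices to find $i$ and $a<b$ with $q_i(a+1)<(1+\tau(a))q_i(a)-n^{-3}$. Suppose instead that
\[
q_i(a+1)-q_i(a)\ge\tau(a)q_i(a)-n^{-3}\qquad\text{for all $i$ and all $a<b$.}
\]
Let $u(a)=\min\{1,(5/4)^{a-b}\}$, so that $u(a)-u(a-1)\le u(a)/5$. Multiply the display by $1-u(a)$ and sum by parts. With expectations taken over $a\sim q_i$, we obtain $\E u/5\ge\E[(1-u)\tau]-n^{-2}$, that is,
\[
\E\tau\le\E[u\,(\tau+1/5)]+n^{-2}.
\]
For $a\ge0.39n$ we have $\tau(a)<-1/5$, and for smaller $a$ the factor $u(a)$ is exponentially small in $n$. So $\E\,\tau(|Y_i|)\le2n^{-2}$ for each $i$. But $\sum_i\tau(|Y_i|)\ge3/n$ always, because the $Y_i$ are disjoint. This is a contradiction.
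\end{proof}

\begin{lemma}\label{lem:spread}
For an absolute constant $C$, there are a random record and a random $\chi\in\{0,1,2\}^n$ that agrees with its coloring outside $D$, such that $\E|D|\le CK$ and $\KL(\chi\,\|\,\mathrm{uniform})\le CK$.
\end{lemma}
\begin{proof}
Take $i$ and $a$ from Claim~\ref{cl:size}, and write $q=q_i$ and $m=m_i$. Then $0.05n+1\le m-a\le n$. Draw a record from $\pi$ conditioned on $|Y_i|=a$, and let $\sigma=(c,\theta)$ be its state.

Join $Y_i$ to $X_i$ by any chain, label it by $\Theta=\theta_i$, and apply Theorem~\ref{thm:chain}. Write $\alpha=\alpha_a$, $\beta=\beta_a$ and $\Lambda=\ln\binom na-H(Y_i)\ge0$. Each value of $X_i$ has probability at most $2^{-n}/(Mq(a))$, so $\Delta_m\le-\ln(Mq(a))=O(K)$. By Claim~\ref{cl:few}, $\Delta_a\ge\Lambda-O(K)$. Thus \eqref{eq:chain} gives
\begin{equation}\label{eq:drift}
\beta-\alpha\ \ge\ \Lambda/n+\alpha/40-O(K/n).
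\end{equation}

\emph{The move.} Given the record, sample the new chain conditioned only on $(Z_a,\Theta)=(Y_i,\theta_i)$, and let $J=J_a$. Recolor $J$ with color $i$ and replace $X_i$ by $Z_m$. Call the new state $\sigma'$. The result is a record, since $(Z_m,\Theta)$ has the law of $(X_i,\theta_i)$ and the other classes only shrink. The thresholds and the law of each witness are unchanged.

Let $\nu$ and $\nu'$ be the laws of the old and new records. For small $s>0$, the measure $\pi+s(\nu'-\nu)$ is a packing of maximum score, so the derivative of $\Psi$ at $s=0$ is not positive. This forces $\pi(\sigma')>0$ almost surely, as the derivative would otherwise be $+\infty$. It also gives
\[
\E\ln\pi(\sigma)-\E\ln\pi(\sigma')+\Pr[c_J=*]\ln n\le0.
\]
Here $\E\ln\pi(\sigma)=\ln(Mq(a))-H(\sigma)$. The state $\sigma'$ has $a+1$ items of color $i$, so Gibbs' inequality gives $\E\ln\pi(\sigma')\le\ln(Mq(a+1))-H(\sigma')$. By Claim~\ref{cl:size},
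\begin{equation}\label{eq:opt}
H(\sigma')-H(\sigma)+\Pr[c_J=*]\ln n\ \le\ \tau(a).
\end{equation}

\emph{The change in entropy.} The tuples $(\sigma,J)$ and $(\sigma',J,c_J)$ determine each other. Also $H(J\mid\sigma)=\ln(n-a)-\alpha$, while $H(J\mid\sigma')\le H(J\mid Z_{a+1},\Theta)=\ln(a+1)-\beta$. Therefore
\begin{equation}\label{eq:change}
H(\sigma')-H(\sigma)\ \ge\ \ln\frac{n-a}{a+1}+\beta-\alpha-H(c_J\mid\sigma',J).
\end{equation}
Let $\Gamma=(Y_i,\theta)$ and $\kappa_j=\Pr[J=j\mid\Gamma]$. Let $\zeta$ be the law on the two ordinary colors other than $i$ and the color $*$, with probabilities proportional to $1,1,1/n$. For $j\notin Y_i$ define
\[
\delta_j=\E\bigl[\,\KL\bigl(\mathrm{law}(c_j\mid c_{-j},\Gamma)\,\big\|\,\zeta\bigr)\,\big|\,\Gamma\,\bigr]\ge0,
\]
where $c_{-j}$ lists all the other colors. Both $\kappa_j$ and $\delta_j$ are functions of $\Gamma$. Given $\Gamma$, the item $J$ is independent of $c$, and $(\sigma',J)$ carries the same information as $(\Gamma,J,c_{-J})$. Hence
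\begin{equation}\label{eq:owner}
H(c_J\mid\sigma',J)-\Pr[c_J=*]\ln n=\ln(2+1/n)-\E\sum_j\kappa_j\delta_j .
\end{equation}
The function $\varphi(x)=\ln\frac{1-x}{2x}$ has $\varphi(\frac13)=0$, $\varphi'(\frac13)=-\frac92$ and $\varphi''\ge2$ on $(0,0.4]$. Evaluating it at $x=\frac{a+1}{n+1}$ shows that
\[
\ln\frac{n-a}{(a+1)(2+1/n)}-\tau(a)\ \ge\ \Bigl(\frac an-\frac13\Bigr)^2-O(1/n).
\]
Combining this with \eqref{eq:drift}--\eqref{eq:owner}, we arrive at
\begin{equation}\label{eq:all}
\Bigl(\frac an-\frac13\Bigr)^2+\frac\Lambda n+\frac\alpha{40}+\E\sum_j\kappa_j\delta_j\ =\ O(K/n).
\end{equation}
All four terms are nonnegative, so each is $O(K/n)$.

\emph{From one item to all items.} Put $\bar\delta_j=\min\{\delta_j,1\}$, and let $u$ be the uniform law on $[n]\setminus Y_i$. We have $u_j\le2\kappa_j+2(\sqrt{u_j}-\sqrt{\kappa_j})^2$ and $\sum_j(\sqrt{u_j}-\sqrt{\kappa_j})^2\le\KL(\kappa\|u)$. The mean of the last quantity is $\alpha$. So \eqref{eq:all} implies
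\begin{equation}\label{eq:sum}
\E\sum_{j\notin Y_i}\bar\delta_j\ \le\ 2n\Bigl(\E\sum_j\kappa_j\delta_j+\alpha\Bigr)=O(K).
\end{equation}
The variational formula for relative entropy gives
\[
\Pr[c_j=*\mid\Gamma]\le\delta_j+\ln\bigl(1+(e-1)\zeta(*)\bigr)\le\delta_j+1/n.
\]
This probability is then at most $\bar\delta_j+1/n$, and $\E|D|=O(K)$ follows.

Obtain $\chi$ from $c$ by giving each item of $D$, independently, a uniform ordinary color other than $i$. Fix $\Gamma$, and let $G=\{j\notin Y_i:\delta_j\le1\}$. By the chain rule and convexity, the law of $c_G$ has relative entropy at most $\sum_{j\in G}\delta_j$ with respect to $\zeta^G$. The recoloring turns $\zeta$ into the uniform law on two colors and cannot increase relative entropy. Each further item outside $Y_i$ adds at most $\ln2$. So the restriction of $\chi$ to $[n]\setminus Y_i$ has relative entropy at most $\sum_j\bar\delta_j$ with respect to a uniform two-coloring.

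Finally, a uniform three-coloring has exactly $a$ items of color $i$ with probability at least $\exp(-\frac92n(\frac an-\frac13)^2)/(n+1)$. The chain rule and convexity now give
\[
\KL(\chi\,\|\,\mathrm{uniform})\le\ln(n+1)+\frac92n\Bigl(\frac an-\frac13\Bigr)^2+\Lambda+\E\sum_j\bar\delta_j,
\]
which is $O(K)$ by \eqref{eq:all} and \eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
Take $k=\lceil2CK\rceil$. Let $\mathcal C$ be the set of three-colorings that agree outside $D$ with some record having $|D|\le k$. By Markov's inequality, the coloring of Lemma~\ref{lem:spread} lies in $\mathcal C$ with probability at least $1/2$. Data processing gives $CK\ge\frac12\ln(3^n/|\mathcal C|)-\ln2$. So step 1 of \textbf{Bundle} picks a member of $\mathcal C$ with probability at least $e^{-k}/4$.

Fix such a $\chi$ and a corresponding record, and let $d=|D|\le k$. Partition $D$ into nonempty sets $D_1,\dots,D_l$ contained in good sets $A_1,\dots,A_l$ with $\sum_jf(A_j)\le\cost(D)$. Consider the event that every item of $D$ lies in exactly one bundle, and that these bundles are distinct. Its probability is
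\[
\frac{k!}{(k-d)!}\left(\frac1{4k}\Bigl(1-\frac1{4k}\Bigr)^{k-1}\right)^d\ \ge\ \Bigl(\frac ke\cdot\frac3{16k}\Bigr)^d\ \ge\ 15^{-k}.
\]
Condition on one such assignment. Let $I_j$ index the bundles that meet $D_j$, and let $I=\bigcup_jI_j$.

The sets $W_{I_j}$ are independent, and $W_{I_j}$ is distributed as $D_j\cup(S\setminus D)$ with $S\sim\mu_p$ for some $p\le|D_j|/(4k)$. Apply \eqref{eq:sprinkle} to the family $\{S:f(S\cup D_j)\le f(A_j)\}$, with $p'=1/4$ and $t=\lfloor k/|D_j|\rfloor\ge k/(2|D_j|)$. Since $A_j$ is good and $f$ is monotone,
\[
\Pr[f(W_{I_j})\le f(A_j)]\ge\gamma^{2|D_j|/k}.
\]
All $l$ of these events hold with probability at least $\gamma^2$.

When they do, the procedure rejects. Indeed, $D\subseteq W_I$, so $B_i\setminus W_I\subseteq Y_i\subseteq X_i$ and $g_i(B_i\setminus W_I)\le v_i(\theta_i)$ for each $i$. By \eqref{eq:state},
\[
-f(B_1\cup B_2\cup W_I)+f(B_1\setminus W_I)+f(B_2\setminus W_I)+\sum_jf(W_{I_j})<0.
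\]
The rejection probability is thus at least $\frac14e^{-k}15^{-k}\gamma^2=(\eps/n)^{O(1)}$.
\end{proof}

\end{document}
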